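\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\cqd}{\hfill$\Box$\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\begin{titlepage}
\mbox{}
\begin{center}
{\bf\Large The roughness of an elastic interface\\
in a random potential\\
in dimension $d=4$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{3cm}

\noindent{\bf Abstract:} We study a harmonic interface in a fractional Brownian potential of Hurst parameter $H$, in the critical dimension $d=4$. On a lattice box of side $L$, the typical height is shown to be of order $(\log L)^{1/(4-2H)}$, for every $H\in(0,1)$, every codimension and every temperature, zero included. In particular, this proves the law $(\log L)^{1/3}$ predicted for random-field disorder. We also find the order of the energy fluctuations and, for periodic boundary conditions, a central limit theorem for the height.
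\end{titlepage}

\section{Introduction}\label{s1}

This paper deals with the random boundary value problem
\begin{eqnarray}\label{1.1}
\Delta u_x&=&\nabla V_x(u_x),\quad\mbox{ for }x\in\Lambda,\\
u_x&=&0,\quad\mbox{ for }x\notin\Lambda,\nonumber
\end{eqnarray}
where $\Lambda=\{1,\dots,L-1\}^d$, $\Delta$ is the nearest-neighbour Laplacian of $\Z^d$ and $u_x\in\R^m$. The potentials $V_x$ are independent centred Gaussian fields on $\R^m$, with $V_x(0)=0$ and
\begin{equation}\label{1.2}
E|V_x(z)-V_x(z')|^2=2\int_{\R^m}\big(1-\cos(q\cdot(z-z'))\big)S(q)\,dq.
\end{equation}
The function $S\ge0$ is even and, for some $H<1$, $q_0\in(0,1]$ and $\kappa\in(0,2]$,\smallskip

\noindent$(S1)$\quad $c|q|^{-m-2H}\le S(q)\le C|q|^{-m-2H}$ for $0<|q|\le q_0$,\\
\noindent$(S2)$\quad $\int_{|q|>q_0}|q|^\kappa S(q)\,dq<\infty$.\smallskip

\noindent The main example is fractional Brownian motion, for which $H\in(0,1)$ and (\ref{1.2}) equals $|z-z'|^{2H}$. Short-range potentials, such as mollified white noise, correspond to $H=-m/2$.

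Since $V_x$ need not be differentiable, (\ref{1.1}) is understood variationally. Set $A=-\Delta$, let $G=A^{-1}$ be the Green function, and define
\begin{equation}\label{1.3}
\En(w)=\frac12\langle w,Aw\rangle+\sum_{x\in\Lambda}V_x(w_x),\qquad w\in\X=(\R^m)^\Lambda.
\end{equation}
The {\it solution at temperature $T=0$} is the minimizer $u$ of $\En$, and we put $\F=\min\En$. For $T>0$ we put $\F=-T\log\int_\X e^{-\En(w)/T}dw$, and the solution $u$ is a random vector whose conditional density, given the noise, is $e^{(\F-\En)/T}$. Expectations are taken over both sources of randomness. Besides this {\it Dirichlet problem} we treat the {\it periodic problem}, in which $\Lambda=(\Z/L\Z)^d$ and $A=-\Delta+L^{-2}$.

The energy (\ref{1.3}) is the standard model of an elastic interface in a disordered medium. For $m=1$ and $H=1/2$ it is used to describe the domain walls of the random-field Ising model \cite{GMa}. For $H\in(0,1)$ the predicted height is $L^{(4-d)/(4-2H)}$ when $d\le3$. In the critical dimension $d=4$, renormalization group computations (see \cite{F}, \cite{EN}) replace $L^{4-d}$ by $\log L$, which gives
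\begin{equation}\label{1.4}
\ell=(\log L)^{\frac1{4-2H}}.
\end{equation}

For fractional Brownian potentials and $T=0$, Dembin, Elboim and Peled \cite{DEP} proved the prediction for $d\le3$, and localization for $d\ge5$ (see also \cite{OPW} for $d=1$). For $d=4$, their bounds leave the height between a power of $\log\log L$ and a power of $\log L$. For short-range potentials in $d=4$, the bounds of Dembin, Elboim, Hadas and Peled \cite{DEHP} are $(\log\log L)^{1/(4+m)}$ and $\log L$. We know of no better estimates. Sharp results in $d=4$ are available for linear potentials, where the energy is convex \cite{DHP}.

Here we prove the prediction (\ref{1.4}) for all $H\in(0,1)$, $m\ge1$ and $T\ge0$, and we show that $\Var\F$ is of order $L^4\ell^{2H}$ (Theorem \ref{t1}). For the periodic problem, the height is asymptotically Gaussian (Theorem \ref{t2}). For short-range potentials, the root mean square height lies between $(\log L)^{1/(4+m)}$ and $(\log L)^{1/4}$, up to constants (Corollary \ref{c1}).

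The logarithm appears because the continuum Green function just fails to be square integrable in dimension four. Mart\'{\i}nez and Sanz-Sol\'e \cite{MS} met this obstacle in the approximation of elliptic SPDEs. They modified the eigenvalues of the discrete Laplacian so as to smooth the Green function, applied $L^2$ theory to the smoothed problem, bounded the error of the smoothing separately, and tied the smoothing parameter to the mesh. Our proofs resemble this plan in two places. To bound the height, we smooth the potential at a scale depending on $L$, and we measure the error by perturbing the eigenvalues of the Laplacian. To prove the central limit theorem, we decompose the solution by means of Green functions smoothed at scales that are powers of the mesh.

In \cite{MS}, estimates on kernels pass to the nonlinear equation because the drift is monotone up to a small Lipschitz term. This is false for (\ref{1.1}). Its substitute, and the main new point of the paper, is a convexity property in law. The solution and the noise seen from it have a log-concave joint law and, up to a determinant, this log-concavity extends to the dependence on $A$. For one site, $T=0$ and a Brownian potential, the law of $u$ is Chernoff's distribution, whose log-concavity was proved by other means in \cite{BW}.

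Section \ref{s2} contains this property, and upper and lower estimates that hold for any positive definite matrix $A$. In Section \ref{s3} we introduce the smoothed Green functions and prove the main results.

We finish with some notation. We write $N=|\Lambda|$ and
$$h_x^2=E|u_x|^2,\qquad h^2=\frac1N\sum_{x\in\Lambda}h_x^2.$$
Matrices are indexed by $\Lambda$ and act on each of the $m$ components of $w\in\X$; their traces and determinants are taken in $\R^\Lambda$. Unless otherwise stated, $c,C$ are positive constants that depend only on $S$, $m$, $d$ and an upper bound for $T$. By $a\asymp b$ we mean $ca\le b\le Ca$.

\section{Study of the equation}\label{s2}

In this section, $\Lambda$ is any finite set and $A$ is any symmetric positive definite matrix.

\subsection{The smoothed noise}\label{s2.1}

Let $B_x,B_x'$, $x\in\Lambda$, be independent white noises on $\R^m$. Fix a smoothing parameter $r\ge1$ and set
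\begin{align*}
U_x(z)&=\int_{|q|\le1/r}\sqrt{S(q)}\,\big[\sin(q\cdot z)\,dB_x(q)+(\cos(q\cdot z)-1)\,dB_x'(q)\big],\\
W_x(z)&=\int_{|q|>1/r}\sqrt{S(q)}\,\big[\sin(q\cdot z)\,dB_x(q)+\cos(q\cdot z)\,dB_x'(q)\big].
\end{align*}
We may take $V_x=U_x+W_x-W_x(0)$. The fields $U(w)=\sum_xU_x(w_x)$ and $W(w)=\sum_xW_x(w_x)$ are independent and satisfy
\begin{equation}\label{2.1}
EU(w)^2\le\delta_r|w|^2,\qquad EW(w)^2=N\sigma_r^2,
\end{equation}
where
$$\delta_r=\int_{|q|\le1/r}|q|^2S(q)\,dq,\qquad\sigma_r^2=\int_{|q|>1/r}S(q)\,dq.$$

An increment of $U_x$ or $W_x$ over a vector $z$ has variance at most $C(|z|^\kappa+|z|^2)$. Hence both fields have continuous versions, and $U_x$, whose spectrum is bounded, is of class ${\mathcal C}^1$. Their oscillations on unit cubes are identically distributed with Gaussian tails, so the Borel--Cantelli lemma shows that both fields are $o(|z|^{3/2})$ at infinity. Thus $\omega=(U,W)$ is a Gaussian element of $\B^2$, where $\B$ is the separable Banach space of continuous functions $f(w)=o(|w|^{3/2})$ on $\X$, with norm $\sup_w|f(w)|/(1+|w|^{3/2})$. By Fernique's theorem, $\|\omega\|$ has Gaussian tails. We refer to \cite{B} for this and the other standard facts on Gaussian measures used below.

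The law of $\omega$ is invariant under the reflection $\omega\mapsto\omega(-\,\cdot)$ and under the shifts
$$\omega\mapsto\omega^z=\big(U(z+\cdot)-U(z),\,W(z+\cdot)\big),\qquad z\in\X.$$
We interpolate between the smoothed problem and the original one through
$$\En_\theta(w)=\frac12\langle w,Aw\rangle+U(w)+\theta W(w),\qquad\theta\in[0,1].$$
Notice that $\En_1-\En$ does not depend on $w$. For $T>0$ and $b\in\X$, set
\begin{equation}\label{2.2}
Z(A,\omega,b)=\int_\X\exp\Big(-\frac{\En_\theta(w)-\En_\theta(0)+\langle b,w\rangle}T\Big)\,dw.
\end{equation}
Let $u^b$ be the solution for the energy $\En_\theta+\langle b,\cdot\rangle$. We still write $u$ for $u^0$.

\begin{lemma}\label{l1}
Fix $\Lambda$ and $p\ge1$.
\begin{enumerate}
\item[(1)] For $T>0$, $E(|u^b|^p\mid\omega)\le C(1+\|\omega\|)^{2p}$. Here $C=C(\Lambda,p)$ is uniform for bounded $T,\theta,b$ and for $A$ in a compact set of positive definite matrices.
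\item[(2)] Almost surely $\En$ has a unique minimizer. For $\theta=1$, both $u$ and $\F$ converge in $L^p(\Omega)$, as $T\downarrow0$, to their values at $T=0$.
\end{enumerate}
\end{lemma}

\noindent{\sc Proof}. Put $M=1+\|\omega\|$. The energy is at most $CM$ on the unit ball, and exceeds this bound by at least $c|w|^2$ when $|w|\ge C'M^2$. In the latter region, the conditional density of $u^b$ is therefore at most $Ce^{-c|w|^2/T}$. This proves (1). The same bounds show that a minimizer exists and that $|\F|\le CM^4$.

A continuous Gaussian process on $\X$ whose increments between distinct points have positive variance has a.s. at most one minimizer (\cite{KP}, Lemma 2.6). This applies to $\En$ by $(S1)$. Laplace's method gives convergence in probability as $T\downarrow0$, and the preceding bounds give uniform integrability. \cqd

For $T>0$, derivatives of $\log Z$ in the parameters are conditional cumulants of functions of polynomial growth. Part (1) therefore justifies all the differentiations under the expectation made below. By part (2), it is enough to prove the propositions of this section for $T>0$.

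The next lemma is the well-known statistical tilt symmetry (\cite{SVBO}; see also \cite{DEHP}).

\begin{lemma}\label{l2}
Let $T>0$. Then $u^b$ has the law of $u-Gb$, and $E\Cov(u\mid\omega)=TG$.
\end{lemma}

\noindent{\sc Proof}. With $z=-Gb$ and $w=z+w'$, we have
$$\frac12\langle w,Aw\rangle+\langle b,w\rangle=\frac12\langle w',Aw'\rangle-\frac12\langle b,Gb\rangle.$$
Hence $u^b-z$ is the solution for the noise $\omega^z$, which proves the first claim. Moreover, since $U$ and $W$ are centred,
$$T\,E\log Z(A,\omega,b)=\frac12\langle b,Gb\rangle+T\,E\log Z(A,\omega,0).$$
The Hessian of the left-hand side at $b=0$ is $T^{-1}E\Cov(u\mid\omega)$. \cqd

\subsection{A log-concavity property}\label{s2.2}

We now look at the noise from the solution. A similar change of viewpoint is used by Dieker and Yakir \cite{DY} in the study of Gaussian extremes. Recall Pr\'ekopa's theorem \cite{P}: integrating a log-concave function on a Euclidean space over some of its variables yields a log-concave function of the others.

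\begin{lemma}\label{l3}
Let $T>0$ and $\theta\in[0,1]$.
\begin{enumerate}
\item[(1)] For every measurable $\Phi\ge0$,
\begin{equation}\label{2.3}
(\det A)^m\,E\,\Phi(\omega^u,Au)=\int_\X E\Big(\frac{\Phi(\omega,b)}{Z(A,\omega,b)}\Big)\,db.
\end{equation}
\item[(2)] For every $\omega_0\in\B^2$, the function $(A,t,b)\mapsto E\big(Z(A,\omega+t\omega_0,b)^{-1}\big)$ is log-concave.
\end{enumerate}
\end{lemma}

\noindent{\sc Proof}. The conditional density of $u$ at a point $z$ is
$$\Big(\int_\X e^{-(\En_\theta(z+w)-\En_\theta(z))/T}\,dw\Big)^{-1}=\frac1{Z(A,\omega^z,Az)}.$$
For each fixed $z$, $\omega^z$ has the law of $\omega$. Fubini's theorem and the substitution $b=Az$ give (\ref{2.3}).

The exponent in (\ref{2.2}) is linear in the triple $(A,\omega,b)$. By H\"older's inequality, $\log Z$ is convex in this triple, that is, $1/Z$ is log-concave. Let $\omega_n$ be the partial sums of an expansion of $\omega$ in independent standard Gaussian variables. Pr\'ekopa's theorem gives (2) with $\omega_n$ in place of $\omega$. Now $\omega_n\to\omega$ in $\B^2$ a.s., and $Ee^{a\|\omega_n\|}\le Ee^{a\|\omega\|}<\infty$ for all $a>0$, by Jensen's inequality. For fixed values of the other parameters, $1/Z$ is continuous in $\omega$ and at most $Ce^{C\|\omega\|}$, as one sees by restricting (\ref{2.2}) to the unit ball. We can thus let $n\to\infty$. \cqd

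\begin{proposition}\label{p1}
For every $T\ge0$, the law of the solution $u$ is symmetric and log-concave. Consequently, for all $x\in\Lambda$ with $h_x>0$ and all $t>0$,
\begin{equation}\label{2.4}
P(|u_x|\le th_x)\le Ct,\qquad P(|u_x|\ge th_x)\le Ce^{-ct}.
\end{equation}
\end{proposition}

\noindent{\sc Proof}. Symmetry comes from the reflection invariance of $\omega$. For $T>0$, Lemma \ref{l3} shows that $Au$ has a log-concave density. Log-concavity of measures is preserved by linear maps and weak limits, which proves the first statement.

A centred real log-concave variable $Y$ of unit variance has density at most $1$ and satisfies $P(|Y|>t)\le e^{1-t}$ (\cite{LV}, Section 5). We apply the first fact to a coordinate of $u_x$ with variance at least $h_x^2/m$, and the second to every coordinate. \cqd

The following lemma compares the solutions for two different matrices. We write $E_A$ to indicate which matrix is used.

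\begin{lemma}\label{l4}
Let $T>0$ and $\theta\in[0,1]$. Let $X$ be a continuous linear functional on $\B^2$, and set $\sigma^2=EX(\omega)^2$ and $Y=X(\omega^u)$. Then $\Var Y\le\sigma^2$ and, for every symmetric matrix $K$,
\begin{equation}\label{2.5}
\Big|\frac d{ds}\Big|_{s=0}E_{A+sK}\,Y\Big|\le\sigma\big(m\tr(GKGK)\big)^{1/2}.
\end{equation}
\end{lemma}

\noindent{\sc Proof}. Let $\omega_0=E(X(\omega)\omega)$. By (\ref{2.3}) and the Cameron--Martin formula,
$$\Psi(A,t):=(\det A)^m\,e^{-t^2\sigma^2/2}\,E_Ae^{tY}=\int_\X E\big(Z(A,\omega+t\omega_0,b)^{-1}\big)\,db.$$
Lemma \ref{l3} and Pr\'ekopa's theorem imply, for small $s$ and all $t$,
$$\Psi(A+sK,t)\,\Psi(A-sK,-t)\le\Psi(A,0)^2=(\det A)^{2m}.$$
Equivalently,
\begin{equation}\label{2.6}
E_{A+sK}e^{tY}\;E_{A-sK}e^{-tY}\le e^{t^2\sigma^2}\det(I-s^2GKGK)^{-m}.
\end{equation}

For $s=0$, the left-hand side equals $E\cosh(t(Y-Y'))$, with $Y'$ an independent copy of $Y$. It is therefore at least $1+t^2\Var Y$. Letting $t\to0$ gives $\Var Y\le\sigma^2$.

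Next, set $\mu(s)=E_{A+sK}Y$. Jensen's inequality and (\ref{2.6}) yield
$$t\big(\mu(s)-\mu(-s)\big)\le t^2\sigma^2-m\log\det(I-s^2GKGK).$$
Take $t=as$ with $a\in\R$, divide by $s^2$ and let $s\to0$. We obtain
$$2a\mu'(0)\le a^2\sigma^2+m\tr(GKGK).$$
Since $a$ is arbitrary, (\ref{2.5}) follows. \cqd

\subsection{Properties of the solution}\label{s2.3}

In the next estimate, the first two terms are the $L^2$ bound for the smoothed problem and the third is the error of the smoothing.

\begin{proposition}\label{p2}
For every $T\ge0$, $r\ge1$ and every symmetric non-negative definite matrix $K$, the solution satisfies
\begin{equation}\label{2.7}
E\langle u,Ku\rangle\le mT\tr(KG)+m\delta_r\tr(KG^2)+2\sigma_r\big(mN\tr(GKGK)\big)^{1/2}.
\end{equation}
\end{proposition}

\noindent{\sc Proof}. Assume $T>0$.\smallskip

\noindent{\sf Step 1. The smoothed problem}. Let $\theta=0$, $a\in\X$ and $\varepsilon>0$. We apply Lemma \ref{l4} to $X(\omega)=U(\varepsilon a)-U(-\varepsilon a)$. The variable $Y=U(u+\varepsilon a)-U(u-\varepsilon a)$ changes sign under the reflection, so it is centred. By (\ref{2.1}), $EY^2\le4\varepsilon^2\delta_r|a|^2$. Letting $\varepsilon\to0$, Fatou's lemma gives
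\begin{equation}\label{2.8}
E\langle a,\nabla U(u)\rangle^2\le\delta_r|a|^2.
\end{equation}
In particular, a.s. the gradient of $e^{-\En_0/T}$ is integrable, and its integral over $\X$ vanishes. With $\bar u=E(u\mid\omega)$, this reads
$$\bar u=-G\,E(\nabla U(u)\mid\omega).$$
By (\ref{2.8}) and Jensen's inequality, $E\langle a,\bar u\rangle^2\le\delta_r|Ga|^2$ for all $a$. Adding the conditional covariance, computed in Lemma \ref{l2}, we get
$$E\langle u,Ku\rangle\le mT\tr(KG)+m\delta_r\tr(KG^2)\qquad\mbox{for }\theta=0.$$

\noindent{\sf Step 2. The error of the smoothing}. Consider the ${\mathcal C}^2$ function
$$F(s,\theta)=-T\,E\log\int_\X\exp\Big(-\frac1T\Big[\frac12\langle w,(A+sK)w\rangle+U(w)+\theta W(w)\Big]\Big)dw.$$
Its derivatives are $\partial_sF=\frac12E_{A+sK}\langle u,Ku\rangle$ and $\partial_\theta F=E_{A+sK}W(u)$. Equality of the mixed derivatives gives
$$\frac d{d\theta}E_A\langle u,Ku\rangle=2\,\frac d{ds}\Big|_{s=0}E_{A+sK}W(u).$$
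We apply (\ref{2.5}) to $X(\omega)=W(0)$, for which $Y=W(u)$ and $\sigma^2=N\sigma_r^2$. For every $\theta$, the right-hand side is then bounded by the last term of (\ref{2.7}). Integration over $\theta\in[0,1]$ ends the proof. \cqd

For the lower bound we test $u$ against a linear functional of the noise, in the manner of Schwartz and Soffer \cite{SS} and of Wehr and Aizenman \cite{WA}. We shall use the following consequence of the Cameron--Martin formula. Write $V(w)=\sum_xV_x(w_x)$. If $\xi$ is a Wiener integral and $g(w)=E(\xi V(w))$, then
\begin{equation}\label{2.9}
E\big(\xi\,\Phi(V)\big)=\frac d{ds}\Big|_{s=0}E\,\Phi(V+sg)
\end{equation}
whenever $\Phi(V)\in L^2(\Omega)$. We also fix a smooth radial function $\rho\ge0$ on $\R^m$, supported in $\{q_0/2\le|q|\le q_0\}$, with $\int q_1^2\rho(q)\,dq=1$.

\begin{proposition}\label{p3}
For every $T\ge0$, $x\in\Lambda$ and every unit vector $\nu\in\R^m$,
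\begin{equation}\label{2.10}
E(\nu\cdot u_x)^2\ge c\sum_{y\in\Lambda}G(x,y)^2\,(1+h_y^2)^{H-1}.
\end{equation}
\end{proposition}

\noindent{\sc Proof}. Assume $T>0$, and define
$$\chi(z)=\int\sin(q\cdot z)\,(q\cdot\nu)\,\rho(q)\,dq.$$
This function has bounded derivatives, $\chi(0)=0$ and $\partial_\nu\chi(0)=1$. Hence, for a large enough constant $C_0\ge1$ and $r_y=C_0(1+h_y^2)^{1/2}$,
\begin{equation}\label{2.11}
E\,\partial_\nu\chi(u_y/r_y)\ge\frac12.
\end{equation}
The Wiener integrals
$$\xi_y=\int r_y^{m+1}\,(r_yq\cdot\nu)\,\rho(r_yq)\,S(q)^{-1/2}\,dB_y(q)$$
are independent and satisfy $E(\xi_yV_y(z))=r_y\chi(z/r_y)$. By $(S1)$, $E\xi_y^2\le Cr_y^{2-2H}$. Set
$$a_y=G(x,y)\,r_y^{2H-2},\qquad\xi=\sum_ya_y\xi_y,\qquad\Sigma=\sum_yG(x,y)^2r_y^{2H-2}.$$
Then $E\xi^2\le C\Sigma$, and $g(w)=E(\xi V(w))=\sum_ya_yr_y\chi(w_y/r_y)$.

By (\ref{2.9}) and Lemma \ref{l2}, with $\theta=1$,
$$E\big(\xi\,T\log Z(A,\omega,b)\big)=-Eg(u^b)=-Eg(u-Gb).$$
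Taking the gradient at $b=0$, we find $E(\xi u)=-G\,E\nabla g(u)$. Together with (\ref{2.11}), this implies
$$-E(\xi\,\nu\cdot u_x)=\sum_yG(x,y)\,a_y\,E\,\partial_\nu\chi(u_y/r_y)\ge\frac\Sigma2.$$
The Cauchy--Schwarz inequality now gives $E(\nu\cdot u_x)^2\ge c\Sigma$. \cqd

\section{Asymptotic behaviour in dimension $d=4$}\label{s3}

From now on $d=4$, $L$ is large, and $A$ is the matrix of the Dirichlet or of the periodic problem.

\subsection{The smoothed Green functions}\label{s3.1}

In the Dirichlet case, the eigenvectors of $A$ are $\prod_i\sin(\pi\beta_ix_i/L)$, $\beta\in\{1,\dots,L-1\}^4$, with eigenvalues $\lambda_\beta=4\sum_i\sin^2(\frac{\pi\beta_i}{2L})$. In the periodic case they are $e^{2\pi i\beta\cdot x/L}$, $\beta\in\Z^4\cap(-L/2,L/2]^4$, with $\lambda_\beta=L^{-2}+4\sum_i\sin^2(\frac{\pi\beta_i}L)$. In both cases,
\begin{equation}\label{3.1}
\lambda_\beta\asymp L^{-2}(1+|\beta|^2).
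\end{equation}

For a set $I$ of frequencies, let $\Pi_I$ be the orthogonal projection on the corresponding eigenvectors. In the periodic case we only use sets invariant under $\beta\mapsto-\beta$ modulo $L$, so that $\Pi_I$ is real. When $I=\{|\beta|\le1/\varepsilon\}$, the kernel $G\Pi_I$ is the analogue, with a sharp cut-off, of the smoothed Green function of \cite{MS}. Define
$$\tau(I)=\frac1N\tr(G^2\Pi_I)=\frac1N\sum_{\beta\in I}\lambda_\beta^{-2},\qquad\tau_x=\sum_{y\in\Lambda}G(x,y)^2,$$
and let $\tau=N^{-1}\tr G^2=N^{-1}\sum_x\tau_x$.

\begin{lemma}\label{l5}
We have $\tr G\le CN$, $\tau\asymp\log L$ and, for $1\le R\le R'$,
\begin{equation}\label{3.2}
\tau(\{R\le|\beta|\le R'\})\le C\big(1+\log(R'/R)\big).
\end{equation}
Moreover, $\tau_x\le C\tau$ for all $x$, and $\tau_x\ge c\tau$ for all but $o(N)$ sites.
\end{lemma}

\noindent{\sc Proof}. The first three claims follow from (\ref{3.1}) by comparing sums with integrals over $\R^4$. The normalized eigenvectors are bounded by $CN^{-1/2}$, whence $\tau_x\le C\tau$. In the periodic case $\tau_x=\tau$ for all $x$.

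For the Dirichlet case, recall that the Green function of $\Z^4$ satisfies $G_\infty(z)\asymp(1+|z|)^{-2}$ (\cite{LL}, Theorem 4.3.1). Suppose that $x$ is at distance at least $\sqrt L$ from $\Z^4\setminus\Lambda$, which excludes $o(N)$ sites. The maximum principle gives $G(x,y)\ge G_\infty(x-y)-C/L$. Summing over $|x-y|\le L^{1/4}$, we get $\tau_x\ge c\log L$. \cqd

We next choose the parameter $r$ according to the $L^2$ norm of the smoothed kernel.

\begin{lemma}\label{l6}
Let $H\in(0,1)$. There is a constant $C_1$ such that, for every set $I$ of frequencies,
\begin{equation}\label{3.3}
\frac1NE|\Pi_Iu|^2\le C_1\big(1+\tau(I)\big)^{\frac1{2-H}}.
\end{equation}
\end{lemma}

\noindent{\sc Proof}. Take $K=\Pi_I$ in Proposition \ref{p2}. Since $\Pi_I$ commutes with $G$ and $\tr G\le CN$,
\begin{equation}\label{3.4}
\frac1NE|\Pi_Iu|^2\le C\big(1+\delta_r\tau(I)+\sigma_r\tau(I)^{1/2}\big).
\end{equation}
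By $(S1)$ and $(S2)$, $\delta_r\le Cr^{2H-2}$ and $\sigma_r\le Cr^H$ for $r\ge1$. For $r=(1+\tau(I))^{1/(4-2H)}$, each term is at most $Cr^2$. \cqd

\subsection{The height and the energy}\label{s3.2}

We can now prove the main result. Recall that $\ell=(\log L)^{1/(4-2H)}$.

\begin{theorem}\label{t1}
Let $d=4$, $m\ge1$, $T\ge0$, and assume $(S1)$, $(S2)$ with $H\in(0,1)$. For the Dirichlet and the periodic problems, the following holds when $L$ is large.
\begin{enumerate}
\item[(1)] The root mean square height satisfies
$$\Big(\frac1N\sum_{x\in\Lambda}E|u_x|^2\Big)^{1/2}\asymp(\log L)^{\frac1{4-2H}}.$$
\item[(2)] For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ such that, for $L\ge L(\varepsilon)$,
$$P\big(C(\varepsilon)^{-1}\ell\le|u_x|\le C(\varepsilon)\ell\big)\ge1-\varepsilon.$$
This holds at every site in the periodic case, and at all but $\varepsilon N$ sites in the Dirichlet case.
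\item[(3)] $\Var\F\asymp L^4(\log L)^{\frac H{2-H}}$.
\end{enumerate}
\end{theorem}

\noindent{\sc Proof}. {\sf Step 1. The mean square height}. Lemma \ref{l6}, with $I$ the set of all frequencies, gives $h\le C\ell$.

For the converse, we sum (\ref{2.10}) over $x$ and use the symmetry of $G$. The weights $\tau_y/(N\tau)$ add up to one and are at most $C/N$, and the function $t\mapsto t^{H-1}$ is convex and decreasing. Therefore
\begin{equation}\label{3.5}
h^2\ge c\tau\sum_y\frac{\tau_y}{N\tau}(1+h_y^2)^{H-1}\ge c\tau\Big(\sum_y\frac{\tau_y}{N\tau}(1+h_y^2)\Big)^{H-1}\ge c\tau(1+h^2)^{H-1}.
\end{equation}
Thus $(1+h^2)^{2-H}\ge c\log L$, and (1) is proved.\smallskip

\noindent{\sf Step 2. Individual sites}. By (\ref{2.4}), it suffices to bound $h_x/\ell$ from above and below. In the periodic case $h_x=h$ and there is nothing to add.

In the Dirichlet case, set $D_x=\sum_yG(x,y)^2(1+h_y^2)$. By Lemma \ref{l5} and (1), $\sum_xD_x\le CN\tau\ell^2$. Markov's inequality and Lemma \ref{l5} show that all but $\varepsilon N$ sites satisfy
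$$h_x^2\le\frac C\varepsilon\,\ell^2,\qquad D_x\le\frac C\varepsilon\,\tau\ell^2,\qquad\tau_x\ge c\tau.$$
At such a site, (\ref{2.10}) and Jensen's inequality yield
$$h_x^2\ge c\,\tau_x^{2-H}D_x^{H-1}\ge c(\varepsilon)\,\tau\,\ell^{2H-2}\ge c(\varepsilon)\,\ell^2.$$
This proves (2).\smallskip

\noindent{\sf Step 3. The energy}. The constants obtained so far are uniform as $T\downarrow0$, so by Lemma \ref{l1} we may assume $T>0$. The derivative of $\F$ with respect to the white noises is the average, under the conditional law of $u$, of the kernel of the Wiener integral $V(w)$. By $(S1)$ and $(S2)$, $EV_x(z)^2\le C(1+|z|^{2H})$. The Gaussian Poincar\'e inequality and Jensen's inequality give
$$\Var\F\le C\sum_xE\big(1+|u_x|^{2H}\big)\le CN(1+h^{2H})\le CN\ell^{2H}.$$

For the lower bound, let $\psi(z)=\int(1-\cos(q\cdot z))\rho(q)\,dq$. This function is continuous, positive for $z\ne0$, and has a positive limit at infinity. Hence $\inf_{|z|\ge1}\psi>0$. For $R\ge1$, the Wiener integral
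$$\xi=-\sum_y\int R^m\rho(Rq)\,S(q)^{-1/2}\,dB_y'(q)$$
satisfies $E\xi^2\le CNR^{-2H}$ and $E(\xi V(w))=\sum_y\psi(w_y/R)$. Choose $R=\ell/C(\frac12)$, with the constant from (2). Then (\ref{2.9}) and (2) imply
$$E(\xi\F)=\sum_yE\psi(u_y/R)\ge cN.$$
Since $\xi$ is centred, $\Var\F\ge(cN)^2/E\xi^2\ge cN\ell^{2H}$. \cqd

The same estimates apply to short-range potentials.

\begin{corollary}\label{c1}
Let $d=4$, $T\ge0$, and assume $(S1)$, $(S2)$ with $H=-m/2$. For both boundary conditions and large $L$,
$$c(\log L)^{\frac1{4+m}}\le h\le C(\log L)^{\frac14}.$$
\end{corollary}

\noindent{\sc Proof}. The proofs of (\ref{3.4}) and (\ref{3.5}) only use $H<1$. The lower bound is a consequence of (\ref{3.5}). Here $S$ is integrable, so $\sigma_r\le C$ and $\delta_r\to0$ as $r\to\infty$. Thus (\ref{3.4}) gives $h^2\le C(1+\tau^{1/2})$. \cqd

\noindent{\bf Remark:} The proof of Theorem \ref{t1} (1) works in every dimension. For $d\le3$ one has $\tau\asymp L^{4-d}$, $\tau_x\le C\tau$ and $N^{-1}\tr G\le\tau^{1/2}$. Hence $h\asymp L^{(4-d)/(4-2H)}$ for $H\in(0,1)$. This extends the roughness exponent found in \cite{DEP} to positive temperature.

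\subsection{Convergence in law}\label{s3.3}

We shall use the following theorem of Klartag \cite{K}.\smallskip

\noindent{\bf (K)}\quad Let $\zeta$ be a random vector in $\R^n$, $n\ge2$, with a log-concave law and covariance matrix at most $a$ times the identity. Then, for every smooth Lipschitz function $f$,
$$\Var f(\zeta)\le Ca\log n\;E|\nabla f(\zeta)|^2,$$
where $C$ is a universal constant.

\begin{theorem}\label{t2}
Consider the periodic problem, under the hypotheses of Theorem \ref{t1}. For every unit vector $\nu\in\R^m$, the standard deviation $\gamma$ of $\nu\cdot u_0$ satisfies $\gamma\asymp\ell$, and $\gamma^{-1}\,\nu\cdot u_0$ converges in law to a standard normal variable as $L\to\infty$. In particular, for the fractional Brownian potential, $\sqrt m\,u_0/h$ converges in law to a standard Gaussian vector of $\R^m$.
\end{theorem}

\noindent{\sc Proof}. Theorem \ref{t1} gives $\gamma\le C\ell$, and then (\ref{2.10}) gives $\gamma^2\ge c\tau\ell^{2H-2}\ge c\ell^2$.

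The field $v_x=\nu\cdot u_x$ is centred and stationary. Its coefficients $\hat v(\beta)$ in the orthonormal Fourier basis are therefore uncorrelated. Writing $v^I=\Pi_Iv$, Lemma \ref{l6} yields
\begin{equation}\label{3.6}
E(v^I_0)^2=\frac1N\sum_{\beta\in I}E|\hat v(\beta)|^2\le C_1\big(1+\tau(I)\big)^{\frac1{2-H}}.
\end{equation}

\noindent{\sf Step 1. A Poincar\'e inequality}. Let $J=\{\beta:\lambda_\beta^2E|\hat v(\beta)|^2>2C_1\}$. By (\ref{3.6}), $2C_1\tau(J)\le C_1(1+\tau(J))$, that is, $\tau(J)\le1$. The vector $\zeta=Av^{J^c}$ has a log-concave law, by Proposition \ref{p1}, and its covariance is at most $2C_1$ times the identity. By {\bf (K)},
\begin{equation}\label{3.7}
\Var f(\zeta)\le C\log L\;E|\nabla f(\zeta)|^2.
\end{equation}

\noindent{\sf Step 2. Decomposition of the Green function}. Fix an integer $k\ge2$, set $R_j=L^{j/k}$ and define
$$I_j=\{\beta\notin J:\ R_{j-1}\log^2L\le|\beta|\le R_j\},\qquad j=1,\dots,k.$$
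Let $I_0$ consist of the remaining frequencies. Put $X_j(x)=v^{I_j}_x$ and $\gamma_j^2=EX_j(0)^2$. Then $v=\sum_{j=0}^kX_j$, $\gamma^2=\sum_{j=0}^k\gamma_j^2$, and $X_j=G\Pi_{I_j}\zeta$ for $j\ge1$.

All frequencies satisfy $|\beta|\le R_k$. Hence (\ref{3.2}) and Step 1 give, for large $L$, $\tau(I_0)\le Ck\log\log L$ and $\tau(I_j)\le Ck^{-1}\log L$, $j\ge1$. By (\ref{3.6}),
\begin{equation}\label{3.8}
\lim_{L\to\infty}\frac{\gamma_0}\gamma=0,\qquad\limsup_{L\to\infty}\,\max_{1\le j\le k}\frac{\gamma_j}\gamma\le Ck^{-\frac1{4-2H}}.
\end{equation}

\noindent{\sf Step 3. Asymptotic independence}. Fix $t\in\R$ and $2\le j\le k$. Set $Y=X_1+\dots+X_{j-1}$ and
$$F(x)=e^{itY(x)/\gamma},\qquad\Phi(x)=e^{itX_j(x)/\gamma}-Ee^{itX_j(0)/\gamma}.$$
We claim that $E(F(0)\Phi(0))\to0$. Let $Q=\{0,\dots,n-1\}^4$, with $n=\lceil L/(R_{j-1}\log L)\rceil$, and let $\bar\Phi$ be the average of $\Phi$ over $Q$. By stationarity, $E(F(x)\Phi(x))$ does not depend on $x$. Averaging over $Q$, we obtain
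\begin{equation}\label{3.9}
|E(F(0)\Phi(0))|\le2\max_{x\in Q}E|F(x)-F(0)|+E|\bar\Phi|.
\end{equation}

The field $Y$ only contains frequencies $|\beta|\le R_{j-1}$. Thus, for $x\in Q$,
$$E|Y(x)-Y(0)|^2\le\Big(\frac{2\pi R_{j-1}|x|}L\Big)^2\gamma^2\le\frac{C\gamma^2}{\log^2L},$$
and the first term in (\ref{3.9}) tends to zero.

The variable $\bar\Phi$ is a centred function of $\zeta$. Its gradient is the image under $G\Pi_{I_j}$ of a vector of norm $|t|\gamma^{-1}n^{-2}$. By (\ref{3.1}), the operator norm of $G\Pi_{I_j}$ is at most $CL^2R_{j-1}^{-2}(\log L)^{-4}$. The gradient is therefore bounded by $C|t|\gamma^{-1}(\log L)^{-2}$. Applying (\ref{3.7}) to the real and imaginary parts, we get $E|\bar\Phi|^2\le Ct^2(\log L)^{-3}$. This proves the claim.

By induction on $j$, and the first part of (\ref{3.8}),
\begin{equation}\label{3.10}
Ee^{itv_0/\gamma}=\prod_{j=1}^kEe^{itX_j(0)/\gamma}+o(1).
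\end{equation}

\noindent{\sf Step 4. Identification of the limit}. Each $X_j(0)$ is centred and log-concave, so $E|X_j(0)|^3\le C\gamma_j^3$. Since $\gamma_j\le\gamma$, Taylor's formula gives
$$\big|Ee^{itX_j(0)/\gamma}-e^{-t^2\gamma_j^2/(2\gamma^2)}\big|\le C(t)\,(\gamma_j/\gamma)^3.$$
The sum of these errors over $1\le j\le k$ is at most $C(t)\max_{j\ge1}\gamma_j/\gamma$. From (\ref{3.8}) and (\ref{3.10}) we conclude that
$$\limsup_{L\to\infty}\big|Ee^{itv_0/\gamma}-e^{-t^2/2}\big|\le C(t)\,k^{-\frac1{4-2H}},$$
and we let $k\to\infty$.

For the fractional Brownian potential, the law of $u_0$ is invariant under orthogonal maps. Then $\gamma^2=h^2/m$ for every $\nu$, and the last assertion follows from the Cram\'er--Wold theorem. \cqd

\noindent{\bf Remark:} We have not shown that $h/\ell$ converges. In the Dirichlet case, Theorem \ref{t1} covers most sites but not a prescribed one. For short-range potentials with $m=1$, the predicted exponent $0.2083\ldots$ (\cite{F}, \cite{EN}) lies in the interval $[\frac15,\frac14]$ given by Corollary \ref{c1}, but our method does not determine it.

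\end{document}
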